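\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Div}{\operatorname{div}}

\title[Sharp dimensional growth of the endpoint gradient bound]{Sharp dimensional growth of the gradient of the centered maximal operator on $W^{1,1}(\R^d)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the best constant in the inequality $\|\nabla Mf\|_1\le \mathbf C_d\|\nabla f\|_1$, where $M$ is the centered Hardy--Littlewood maximal operator on $\R^d$, is comparable to $\sqrt d\log(2d)$. For a single directional derivative of $Mf$ the sharp order is $\log(2d)$. The lower bound is due to Carneiro and Weigt, who obtained the matching upper bound for two classes of radial functions. We obtain it for all functions of bounded variation.
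\end{abstract}

\maketitle

\section{Introduction}

For $f\in L^1_{\rm loc}(\R^d)$ and $x\in\R^d$, the centered Hardy--Littlewood maximal function is
\[
Mf(x):=\sup_{r>0}A_r|f|(x),\qquad\text{where}\qquad A_rg(x):=\fint_{B(x,r)}g(y)\dd y.
\]
Kinnunen \cite{Ki} showed that $|\nabla Mf|\le M|\nabla f|$ a.e.\ for $f\in W^{1,p}(\R^d)$ and $p>1$. By Stein's theorem \cite{St,SS}, it follows that $\|\nabla Mf\|_p\le C_p\|\nabla f\|_p$ with a constant that does not depend on $d$. This reasoning breaks down at $p=1$, and Haj\l asz and Onninen \cite{HO} asked whether one nevertheless has
\begin{equation}\label{HO}
\|\nabla Mf\|_{L^1(\R^d)}\le \mathbf C_d\,\|\nabla f\|_{L^1(\R^d)}\qquad\text{for all }f\in W^{1,1}(\R^d).
\end{equation}
From now on $\mathbf C_d$ is the best constant in \eqref{HO}.

For $d=1$ the question was answered in \cite{Ta,AP} for the non-centered operator, and by Kurka \cite{Ku} for $M$. In higher dimensions, the first results concerned variants of $M$: non-centered balls and radial functions \cite{Lu2}, non-centered cubes \cite{We2}, and the fractional maximal operators, for which boundedness was proved by Weigt \cite{We1} and continuity by Beltran, Gonz\'alez-Riquelme, Madrid and Weigt \cite{BGMW}. The inequality \eqref{HO} itself was recently established for $d=2$ by OpenAI \cite{OA}. Long \cite{Lo} extended that argument to all dimensions, with an unspecified dimensional constant.

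This leaves open what becomes of Stein's dimension-free bound at the endpoint. Carneiro and Weigt \cite{CW} raised the problem of the sharp dependence on $d$, in the wider setting of radially decreasing kernels. By computing the maximal function of a ball they found that $\mathbf C_d\ge c\sqrt d\log d$. They also proved an upper bound of this order when $f$ is a radial characteristic function, and when $f$ is non-negative and radially decreasing. To our knowledge, not even a polynomial upper bound has appeared for general $f$. We show that their example gives the true order of growth.

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that, for every $d\ge1$,
\begin{equation}\label{main}
c\sqrt d\,\log(2d)\le \mathbf C_d\le C\sqrt d\,\log(2d).
\end{equation}
Moreover, for every $f\in W^{1,1}(\R^d)$ the function $Mf$ is weakly differentiable, and
\begin{equation}\label{directional}
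\|\partial_\theta Mf\|_{L^1(\R^d)}\le C\log(2d)\,\|\nabla f\|_{L^1(\R^d)}
\end{equation}
for every unit vector $\theta$. The order $\log(2d)$ is optimal. Both \eqref{HO} and \eqref{directional} hold for $f\in BV(\R^d)$, with total variations in place of $L^1$ norms.
\end{theorem}

The upper bound in \eqref{main} follows from \eqref{directional} by averaging in $\theta$. Our proof does not assume that $\mathbf C_d$ is finite, so it also gives a short, self-contained proof of \eqref{HO} in every dimension.

The general scheme is the one introduced in \cite{OA} and used in \cite{Lo}. On each dyadic band of radii, one bounds the part of the gradient that points against a given direction. One then selects directions at random, keeps them fixed along runs of consecutive scales, and integrates by parts. The sweep by tangent balls in the proof of Lemma \ref{lem:quotient}, including Lemma \ref{lem:count}, is also an idea of \cite{OA}.

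To reach the sharp order we need three new ingredients. The first is a formula for $\partial_vA_rg$ which spreads the mass of the ball, normally concentrated within $r/d$ of its boundary, over all radii while keeping enough positivity. It gives a \emph{dimension-free} estimate on one band (Lemma \ref{lem:free}). The second is a comparison between derivatives and difference quotients of the maximal function (Lemma \ref{lem:quotient}). It shows that, on a band of radii $r$, the features of $f$ at scales below $r/d^{C}$ contribute a geometrically decaying error. The third is a rule for choosing directions which uses neither nets on the sphere nor covering lemmas, and whose cost is $O(\log(2d))$ (Proposition \ref{prop:cost}). In the end each band interacts with only $O(\log(2d))$ scales of $f$, which accounts for the factor in \eqref{directional}.

Section \ref{sec:radii} treats a single band, and the directions are constructed in Section \ref{sec:directions}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}.

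\subsubsection*{Notation}
The letters $c,C$ stand for positive absolute constants, which may change from line to line; the constants implicit in $O(\cdot)$ are absolute too. We write $a_-=\max\{-a,0\}$, $a_+=\max\{a,0\}$ and $\partial_v=v\cdot\nabla$, also when $|v|\ne1$. The unit ball has volume $\omega_d$, and $\phi_r:=\one_{B(0,r)}/(\omega_dr^d)$, so that $A_rg=\phi_r*g$. For $E\subset\R^d$ we put $E^s:=E+B(0,s)$. Throughout,
\begin{equation}\label{N}
N:=\lceil 24\log_2d\rceil+N_0\qquad\text{and}\qquad \Lambda:=2^N\ge 2^{N_0}d^{24},
\end{equation}
where $N_0$ is a sufficiently large absolute integer.

\section{Good radii in a single band}\label{sec:radii}

In this section $g\in C_c^\infty(\R^d)$ is real valued, $e$ is a unit vector and $v\in\R^d$ satisfies $|v-e|\le1/2$. The failure of $p\in\R^d$ to point in the direction $e$ is measured by
\[
\nu_e(p):=|p|-e\cdot p\ge0.
\]
We shall repeatedly use that
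\begin{equation}\label{cone}
\big|p-|p|e\big|^2=2|p|\,\nu_e(p)\qquad\text{and}\qquad v\cdot p\ge\tfrac12|p|-\nu_e(p).
\end{equation}

\subsection{The truncated maximal function}
For $t>0$ let
\[
S_tg(x):=\max_{t\le r\le2t}A_rg(x).
\]
This is a compactly supported Lipschitz function. We call $r\in[t,2t]$ a \emph{good radius} at $x$ if it attains the maximum. In that case $S_tg-A_rg$ has a minimum at $x$, which gives Luiro's formula \cite{Lu1,HM}:
\begin{equation}\label{luiro}
\nabla S_tg(x)=A_r(\nabla g)(x)\qquad\text{whenever $S_tg$ is differentiable at $x$.}
\end{equation}
By the same argument, the gradient of a finite maximum of Lipschitz functions agrees a.e.\ with the gradient of any of the functions attaining it.

\subsection{A dimension-free estimate}
By \eqref{cone} one has $(\partial_vA_rg)_-\le A_r(\nu_e(\nabla g))$. However, $\sup_{1\le r\le2}\phi_r$ has integral $1+d\log2$, so this bound loses a factor $d$. The next lemma removes the loss.

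\begin{lemma}\label{lem:free}
For every $t>0$ and every measurable $E\subset\R^d$,
\[
\int_E\sup_{t\le r\le2t}(\partial_vA_rg)_-\le C\int_{E^{2t}}\nu_e(\nabla g).
\]
\end{lemma}

\begin{proof}
We may take $t=1$. For $d\le4$ the bound just mentioned suffices, so let $n:=d-2\ge3$. Fix a two-dimensional subspace $\Pi$ containing $e$ and $v$. Write points as $y+s\omega$, with $y\in\Pi$, $s\ge0$ and $\omega$ in the unit sphere of $\Pi^\perp$. On the unit disk $D\subset\Pi$ let $\rho(y):=(1-|y|^2)^{1/2}$, and put $c_n:=(n+2)/(2\pi)$. We claim that
\begin{equation}\label{identity}
\partial_vA_1g(0)=c_n\int_0^1\!\!\int_D\fint\Big(v+(n-1)\lambda\frac{v\cdot y}{\rho}\,\omega\Big)\cdot\nabla g(y+\lambda\rho\omega)\,\rho^n\dd\omega\dd y\dd\lambda .
\end{equation}
Let $G(y,s):=\fint g(y+s\omega)\dd\omega$. An integration by parts in $y$ gives
\[
\partial_vA_1g(0)=c_n\int_D\int_0^{\rho}\partial_vG(y,s)\,ns^{n-1}\dd s\dd y=-c_n\int_DG(y,\rho)\,\partial_v(\rho^n)\dd y .
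\]
Insert the identity $G(y,\rho)=\int_0^1\big(G+\lambda\rho\,\partial_sG\big)(y,\lambda\rho)\dd\lambda$, and integrate by parts in the first of the two resulting terms. This yields
\[
\partial_vA_1g(0)=c_n\int_0^1\!\!\int_D\big(\partial_vG-(n-1)\lambda\,(\partial_v\rho)\,\partial_sG\big)(y,\lambda\rho)\,\rho^n\dd y\dd\lambda ,
\]
which is \eqref{identity} because $\partial_v\rho=-v\cdot y/\rho$.

For $p\ne0$ let $\Theta(p,\omega):=n(\omega\cdot p)^2/|p|$, and let $\Theta(0,\omega):=0$. Since $\omega\perp e$, we have $\omega\cdot p=\omega\cdot(p-|p|e)$, so \eqref{cone} implies
\begin{equation}\label{Theta}
\fint\Theta(p,\omega)\dd\omega\le2\nu_e(p).
\end{equation}
If $|b|\le\frac32n|y|/\rho$, then \eqref{cone} and the arithmetic-geometric mean inequality give
\[
(v+b\omega)\cdot p\ge\tfrac12|p|-\nu_e(p)-|b||\omega\cdot p|\ge-\nu_e(p)-2n|y|^2\rho^{-2}\,\Theta(p,\omega).
\]
Apply this in \eqref{identity}, translated to $x\in E$ and dilated by $r\in[1,2]$. Replace $y$ by $y/r$, and then $\lambda$ by $s=r\lambda\rho(y/r)$. As $\rho(y/r)\le\rho(y/2)$ and $n\ge3$, we obtain
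\[
(\partial_vA_rg(x))_-\le c_n\int_0^2\!\!\int_{2D}\fint\Big(\rho(\tfrac y2)^{n-1}\nu_e(p)+2n|y|^2\rho(\tfrac y2)^{n-3}\,\Theta(p,\omega)\Big)\dd\omega\dd y\dd s,
\]
where $p=(\one_{E^2}\nabla g)(x+y+s\omega)$. The right-hand side does not depend on $r$. Integrate it first over $x\in\R^d$, and then in $\omega$ using \eqref{Theta}. The lemma follows, since $\int_D\rho^{n-1}=2\pi/(n+1)$ and $\int_D|y|^2\rho^{n-3}=4\pi/(n^2-1)$.
\end{proof}

\subsection{Derivatives and difference quotients}
Lemma \ref{lem:free} cannot be summed over all bands, because it counts the fine features of $g$ in each of them. To discard these features we use that the radius is optimal. We need an elementary lemma.

\begin{lemma}\label{lem:count}
Let $m:\R\to[0,\infty)$ be non-decreasing and let $a,b,\delta>0$. Then
\[
\big|\{\rho:\ m(\rho-\delta)\le a,\ m(\rho+\delta)-m(\rho-\delta)\ge b\}\big|\le2\delta(1+a/b).
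\]
\end{lemma}

\begin{proof}
Let $\tilde m:=\min\{m,a+b\}$. The non-negative function $\tilde m(\cdot+\delta)-\tilde m(\cdot-\delta)$ is at least $b$ on this set, and its integral is at most $2\delta(a+b)$.
\end{proof}

We shall also use the kernel $\kappa(w):=4\omega_d^{-1}\max\{1,|w|\}^{-d-1}$. It satisfies
\begin{equation}\label{kappa}
\phi_r\le\kappa\ \text{ for }1\le r\le4,\qquad \int\kappa=4(d+1),\qquad \log\kappa\text{ is $(d+1)$-Lipschitz.}
\end{equation}

\begin{lemma}\label{lem:quotient}
There is an absolute constant $c_0>0$ such that, for $0<h\le c_0/d$ and every measurable $E\subset\R^d$,
\[
\int_1^2\!\!\int_E(\partial_vS_tg)_-\dd x\dd t\le\int_1^2\!\!\int_E\frac{\big(S_tg(x)-S_tg(x-hv)\big)_-}{h}\dd x\dd t+Cd^3h^{1/4}\int_{E^4}\nu_e(\nabla g).
\]
\end{lemma}

\begin{proof}
Let $\varepsilon:=h^{1/4}$ and $\mathrm d\mu:=|\nabla g|\dd x$, and define
\[
H:=\kappa*\big(\one_{E^4}\,\nu_e(\nabla g)\big),\qquad T(x,\rho):=\omega_d\rho^dH(x).
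\]
If $H\equiv0$, the left-hand side vanishes by \eqref{cone} and \eqref{luiro}. Otherwise $H>0$ everywhere and, by \eqref{kappa}, $T$ changes by at most an absolute factor when $x$ and $\rho\ge1/2$ change by $O(1/d)$. It suffices to prove the inequality with $Cd^2\varepsilon\int H$ as its last term.

Let $t\in[1,2]$, and let $x\in E$ be a point where $S_tg$ is differentiable and $\partial_vS_tg(x)<0$. Let $r$ be a good radius at $x$, and let $B:=B(x,r)$. By \eqref{cone} and \eqref{luiro},
\begin{equation}\label{bad}
\mu(B)\le2T(x,r)\qquad\text{and}\qquad(\partial_vS_tg(x))_-\le H(x).
\end{equation}
Note that we have no control of $\mu$ outside $B$.

\smallskip\noindent\emph{Step 1: a competitor at $x-hv$.}
Let $B':=B(x-hv,r+\beta h)$. Here we assume either that $\beta=0$, or that $|\beta|\le3/2$ and $t+2h<r<2t-2h$. In both cases $r+\beta h\in[t,2t]$. With $\zeta(z):=v\cdot(z-x)/|z-x|$, we claim that
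\begin{equation}\label{competitor}
(\partial_vS_tg(x))_-\le\frac{\big(S_tg(x)-S_tg(x-hv)\big)_-}{h}+Cd^2hH(x)+\frac C{|B|}\int_{B\triangle B'}\big(|\beta-\zeta|+h\big)\dd\mu .
\end{equation}
In polar coordinates about $x$ we have $B'=\{x+\rho\theta:0\le\rho<R(\theta)\}$, where
\begin{equation}\label{R}
-Ch^2\le R(\theta)-r-h(\beta-v\cdot\theta)\le0 .
\end{equation}
In particular, $B\triangle B'$ lies in the shell $\Sigma:=\{z:\big||z-x|-r\big|\le4h\}$. Let $g_B:=A_rg(x)=S_tg(x)$. Then
\[
\int_{B'}(g-g_B)=\int_{\mathbb S^{d-1}}\int_r^{R(\theta)}\big(g(x+\rho\theta)-g_B\big)\rho^{d-1}\dd\rho\dd\theta .
\]
Replacing $g(x+\rho\theta)$ by $g(x+r\theta)$ produces an error of at most $Ch\int_{B\triangle B'}(|\beta-\zeta|+h)\dd\mu$, because $\rho^{d-1}$ is comparable to $r^{d-1}$ on $\Sigma$. What remains is
\[
\int_{\partial B}(g-g_B)\big(h\beta-h\zeta+O(dh^2)\big).
\]
The term with $\beta$ vanishes. Indeed, $\int_{\partial B}(g-g_B)=|B|\,\partial_rA_rg(x)$, which is zero if $t<r<2t$. By the divergence theorem and \eqref{luiro}, $\int_{\partial B}(g-g_B)\zeta=|B|\,\partial_vS_tg(x)$. For the last term we use the inequality of Acosta and Dur\'an \cite{AD}, namely that $\int_\Omega|g-\fint_\Omega g|\le\frac12\operatorname{diam}(\Omega)\int_\Omega|\nabla g|$ for bounded convex domains $\Omega$. Together with the divergence theorem for $|g(z)-g_B|(z-x)/r$, it gives
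\[
\int_{\partial B}|g-g_B|\le\frac dr\int_B|g-g_B|+\mu(B)\le(d+1)\mu(B).
\]
Since $|B'|=|B|(1+O(dh))$ and $S_tg(x-hv)\ge\fint_{B'}g$, the claim \eqref{competitor} now follows from \eqref{bad}.

\smallskip\noindent\emph{Step 2: radii near the ends of the band.}
Suppose that $|r-t_0|\le2h$ for some $t_0\in\{t,2t\}$, and take $\beta=0$. If $\mu(\Sigma)\le\varepsilon T(x,r)$, the two error terms in \eqref{competitor} are at most $Cd^2\varepsilon H(x)$. Otherwise we use the second bound in \eqref{bad}, and observe that $m(\rho):=\mu(B(x,\rho))$ satisfies
\[
m(t_0-6h)\le CT(x,t_0),\qquad m(t_0+6h)-m(t_0-6h)\ge c\,\varepsilon T(x,t_0).
\]
Split $[1,4]$ into intervals of length $1/d$ and apply Lemma \ref{lem:count} on each. For fixed $x$, this shows that the set of such $t_0$ has measure at most $Cdh/\varepsilon$. Hence the errors in this step contribute at most $Cd^2\varepsilon\int H$.

\smallskip\noindent\emph{Step 3: the remaining radii.}
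Suppose that $t+2h<r<2t-2h$. Let $\beta$ be the largest number in $[-3/2,3/2]$ such that
\[
\mu(\Sigma\cap\{\zeta<\beta\})\le\varepsilon T(x,r).
\]
By \eqref{R}, $B'\setminus B\subset\Sigma\cap\{\zeta<\beta\}$. The set $\Sigma\cap\{\zeta<\beta\}$ contributes $O(\varepsilon T(x,r))$ to the integral in \eqref{competitor}. So does $B\cap\{\beta\le\zeta\le\beta+\varepsilon\}$, by \eqref{bad}. We are left with the points $z\in\Sigma\cap B$ with $\zeta(z)>\beta+\varepsilon$.

If there is such a point, then $\beta<3/2$, and maximality gives $\mu(\Sigma\cap\{\zeta\le\beta\})\ge\varepsilon T(x,r)$. Every point of $\Sigma\cap\{\zeta\le\beta\}$ is at distance at least $\varepsilon/2$ from $z$. Thus $\rho:=|x-z|$ lies in $[3/4,4]$, and
\begin{equation}\label{pairs}
\mu(B(x,\rho))\le CT(x,\rho),\qquad
\mu\big(\{y:\big||y-x|-\rho\big|\le8h,\ |y-z|\ge\varepsilon/2\}\big)\ge\varepsilon T(x,\rho).
\end{equation}
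Let $\mathcal E$ be the set of all pairs $(x,z)$ with $\rho=|x-z|\in[3/4,4]$ that satisfy \eqref{pairs}. It does not depend on $t$. To finish the proof it suffices to show that
\begin{equation}\label{sweep}
\iint_{\mathcal E}\frac{\mathrm d\mu(z)\dd x}{\omega_d|x-z|^d}\le Cd^2\varepsilon\int H .
\end{equation}

\smallskip\noindent\emph{Step 4: proof of \eqref{sweep}.}
Fix $z$ and a unit vector $\theta$. Put $x_\rho:=z+\rho\theta$ and $m(\rho):=\mu(B(x_\rho,\rho))$, with $m(\rho):=0$ for $\rho\le0$. A point $y$ belongs to $B(x_\rho,\rho)$ if and only if $|y-z|^2<2\rho\,\theta\cdot(y-z)$, so $m$ is non-decreasing.

Suppose that $(x_\rho,z)\in\mathcal E$, and let $y$ belong to the second set in \eqref{pairs}. Then
\[
\big||y-z|^2-2\rho\,\theta\cdot(y-z)\big|=\big||y-x_\rho|^2-\rho^2\big|\le Ch=C\varepsilon^4 .
\]
Since $|y-z|\ge\varepsilon/2$ and $c_0$ is small, it follows that $\theta\cdot(y-z)\ge c\varepsilon^2$. Hence $y$ enters the balls $B(x_{\rho'},\rho')$ at a parameter $\rho'$ with $|\rho'-\rho|<\delta:=C\varepsilon^2$. Therefore
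\[
m(\rho)\le CT(x_\rho,\rho),\qquad m(\rho+\delta)-m(\rho-\delta)\ge\varepsilon T(x_\rho,\rho).
\]
Split $[1/2,4]$ into $14d$ intervals of length $1/(4d)$. Suppose that one of them, $I\subset[3/4,4]$, contains some $\rho$ with $(x_\rho,z)\in\mathcal E$. By Lemma \ref{lem:count}, the set of all such $\rho\in I$ has measure at most $C\delta/\varepsilon\le Cd\varepsilon|I|$. By monotonicity, every $\rho'$ in the interval preceding $I$ satisfies $(x_{\rho'},z)\in\mathcal F$, where
\[
\mathcal F:=\big\{(x,z):\ \tfrac12\le|x-z|\le4,\ \ \mu(B(x,|x-z|))\le C_1T(x,|x-z|)\big\}
\]
and $C_1$ is a suitable absolute constant. In polar coordinates about $z$, the measure $|x-z|^{-d}\dd x$ is $\rho^{-1}\dd\rho\dd\theta$. Consequently
\[
\iint_{\mathcal E}\frac{\mathrm d\mu(z)\dd x}{\omega_d|x-z|^d}\le Cd\varepsilon\iint_{\mathcal F}\frac{\mathrm d\mu(z)\dd x}{\omega_d|x-z|^d}.
\]
Now fix $x$ and one of the $14d$ intervals $I$. By the definition of $\mathcal F$, the points $z$ with $|x-z|\in I$ and $(x,z)\in\mathcal F$ have $\mu$-measure at most $CT(x,\min I)$. Hence the last double integral is at most $Cd\int H$, and \eqref{sweep} follows.
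\end{proof}

\subsection{Smoothing}
A difference quotient at scale $h$ is insensitive to smoothing at a much smaller scale, provided that its direction is slightly adjusted.

\begin{lemma}\label{lem:smooth}
Let $0<s\le h\le1/10$, $t\in[1,2]$ and $v':=v-4(s/h)e$. For every measurable $E\subset\R^d$,
\[
\int_E\frac{\big(S_tg(x)-S_tg(x-hv)\big)_-}{h}\dd x\le\int_{E^{4h}}\big(\partial_{v'}S_t(A_sg)\big)_-+Cd\,\frac sh\int_{E^5}\nu_e(\nabla g).
\]
\end{lemma}

\begin{proof}
For $|w|\le s$, \eqref{cone} gives $(2se+w)\cdot p\ge-2s\,\nu_e(p)$. Integrating along segments and averaging in $w$, we get
\[
A_sg(z-2se)-2s\,\nu^-(z)\le g(z)\le A_sg(z+2se)+2s\,\nu^+(z),
\]
where $\nu^\pm$ are averages of translates of $\nu_e(\nabla g)$ by vectors of length at most $3s$. Thus
\begin{align*}
S_tg(x)-S_tg(x-hv)\ge{}&S_t(A_sg)(x-2se)-S_t(A_sg)(x-hv+2se)\\
&-2sS_t\nu^-(x)-2sS_t\nu^+(x-hv).
\end{align*}
The two points in the first line differ by $hv'$, and both lie in $B(x,4h)$. Write the difference as an integral of $\partial_{v'}S_t(A_sg)$ along the segment joining them, and integrate over $x\in E$. The terms in the second line only involve values of $\nu_e(\nabla g)$ on $E^5$, and they are estimated with \eqref{kappa}.
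\end{proof}

For $j\in\mathbb Z$, let $\eta_j:=\phi_{2^j}*\phi_{2^{j-1}}*\cdots$. This is a probability density supported in $\overline{B}(0,2^{j+1})$. For $f\in C_c^\infty(\R^d)$ we write
\[
f_j:=\eta_j*f,\qquad\text{so that}\qquad f_j=A_{2^j}f_{j-1}.
\]
The following proposition is all that we shall need from this section.

\begin{proposition}\label{prop:band}
Let $f\in C_c^\infty(\R^d)$, $j\in\mathbb Z$ and $|v-e|\le1/3$, and let $E\subset\R^d$ be open. Then
\[
\int_1^2\!\!\int_E(\partial_vS_{2^jt}f)_-\dd x\dd t\le C\sum_{n\ge N}2^{-(n-N)/8}\int_{E+B(0,6\cdot2^j)}\nu_e(\nabla f_{j-n}).
\]
\end{proposition}

\begin{proof}
By scaling we may take $j=0$. Let $D(g,v,E):=\int_1^2\int_E(\partial_vS_tg)_-$. For $n>N$, apply Lemmas \ref{lem:quotient} and \ref{lem:smooth} with $g=f_{-n}$, $h=2^{-n/2}$ and $s=2^{1-n}$. By \eqref{N} we have $d^3h^{1/4}\le2^{-(n-N)/8}$. So, whenever $|\tilde v-e|\le1/2$,
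\[
D(f_{-n},\tilde v,\tilde E)\le D\big(f_{-n+1},\tilde v-8he,\tilde E^{4h}\big)+C2^{-(n-N)/8}\int_{\tilde E^5}\nu_e(\nabla f_{-n}).
\]
Start from $(v,E)$ at some large $n$ and iterate down to $N$. Since $\sum_{n>N}8\cdot2^{-n/2}\le1/6$, the directions stay within $1/2$ of $e$ and the sets stay inside $E^1$. The final term, which involves $f_{-N}$, is bounded by Lemma \ref{lem:free} and \eqref{luiro}. This proves the desired bound for $D(f_{-n},v,E)$, uniformly in $n$.

Finally, $S_tf_{-n}\to S_tf$ uniformly as $n\to\infty$. The quantity $\int_E(\partial_vu)_-$ is the supremum of $\int u\,\partial_v\psi$ over $\psi\in C_c^1(E)$ with $0\le\psi\le1$, so it is lower semicontinuous in $u$. We conclude by Fatou's lemma.
\end{proof}

\section{Directions}\label{sec:directions}

Fix $f\in C_c^\infty(\R^d)$ with $\|\nabla f\|_1=1$, and an integer $J\ge1$. The \emph{levels} are the integers $j$ with $|j|\le J$, and sums over $j$ range over the levels. We construct random unit vectors $\sigma_j(x)$ that follow the direction of $\nabla f$ at scale $2^j$, but change as rarely as possible.

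\subsection{Cancellation under smoothing}
Let $e_j(y):=\nabla f_{j+2N}(y)/|\nabla f_{j+2N}(y)|$, with a fixed unit vector where the gradient vanishes. For $n\ge0$, let $k_{j,n}:=\phi_{2^{j+2N}}*\cdots*\phi_{2^{j-n+1}}$, so that $f_{j+2N}=k_{j,n}*f_{j-n}$. Define
\[
\nu_{j,n}(z):=\int k_{j,n}(y-z)\,\nu_{e_j(y)}\big(\nabla f_{j-n}(z)\big)\dd y .
\]
By Fubini's theorem, $\int\nu_{j,n}=\|\nabla f_{j-n}\|_1-\|\nabla f_{j+2N}\|_1$. The norms $\|\nabla f_i\|_1$ are non-increasing in $i$ and at most $1$, so the sum over $j$ telescopes:
\begin{equation}\label{telescope}
\sum_j\int\nu_{j,n}\le n+2N .
\end{equation}

\subsection{Random directions}
Put $\ell_j:=2^j\Lambda$ and $L_j:=2^j\Lambda^2=2^{j+2N}$. For each level $j$ we choose the following objects, all of them independently:
\begin{itemize}
\item a uniformly random translate $\CQ_j$ of the grid of half-open cubes of side $\ell_j$;
\item a vector $\xi_j$ with density $\phi_{(1-1/(2d))L_j}*\eta_{j+2N-1}$;
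\item a number $U_j$, uniformly distributed in $[0,1)$.
\end{itemize}
We write $Q_j(x)$ for the cube of $\CQ_j$ that contains $x$. To $Q\in\CQ_j$, with center $c_Q$, we attach the direction $e_Q:=e_j(c_Q+\xi_j)$.

\begin{lemma}\label{lem:sample}
Fix the grid $\CQ_j$, and let $\E_{\xi_j}$ denote expectation in $\xi_j$ alone. If $Q\in\CQ_j$, $\operatorname{dist}(z,Q)\le\ell_j$ and $n\ge0$, then $\E_{\xi_j}\nu_{e_Q}(\nabla f_{j-n}(z))\le2\nu_{j,n}(z)$.
\end{lemma}

\begin{proof}
Write $k_{j,n}=\phi_{L_j}*k'$, where $k'$ is the convolution of the remaining factors. Then $\eta_{j+2N-1}=k'*\eta_{j-n}$. Hence the density of $c_Q+\xi_j-z$ is an average of translates of $\phi_{(1-1/(2d))L_j}*k'$ by vectors of length at most $|c_Q-z|+2^{j+1}\le3\sqrt d\,\ell_j\le L_j/(2d)$. Each of these translates is at most $(1-\frac1{2d})^{-d}k_{j,n}\le2k_{j,n}$.
\end{proof}

Let
\[
\gamma(\sigma,e):=\min\big\{1,(10|\sigma-e|-1)_+^2\big\}.
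\]
We define the \emph{state} $X_j(x)=(a_j(x),\sigma_j(x))$ by downward induction, beginning with $X_{J+1}:=(J+1,0)$. If $U_j<\gamma(\sigma_{j+1}(x),e_{Q_j(x)})$, we say that $x$ \emph{restarts} at level $j$, and we set $X_j(x):=(j,e_{Q_j(x)})$. Otherwise we set $X_j(x):=X_{j+1}(x)$. Every point restarts at level $J$. Since $\gamma(\sigma,e)=1$ when $|\sigma-e|\ge1/5$, we always have
\begin{equation}\label{close}
|\sigma_j(x)-e_{Q_j(x)}|\le1/5 .
\end{equation}

We record two properties of $\gamma$. Let $e$ be a unit vector, let $\sigma$ be a unit vector or zero, and let $p\ne0$ and $\hat p:=p/|p|$. The function $\sqrt{\gamma(\sigma,\cdot)}$ is $10$-Lipschitz, and $|p||e-\hat p|^2=2\nu_e(p)$. Therefore
\begin{equation}\label{gamma1}
|p|\gamma(\sigma,e)\le2|p|\gamma(\sigma,\hat p)+400\nu_e(p),\qquad
|p|\gamma(\sigma,\hat p)\le2|p|\gamma(\sigma,e)+400\nu_e(p).
\end{equation}
Moreover,
\begin{equation}\label{gamma2}
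\gamma(\sigma,e)\,(e-\sigma)\cdot p\ge\tfrac1{400}\gamma(\sigma,e)|p|-2\nu_e(p).
\end{equation}
This is clear if $\sigma=0$ or $\gamma(\sigma,e)=0$. In the remaining case $|\sigma-e|\ge1/10$, and it follows from $(e-\sigma)\cdot p=\nu_\sigma(p)-\nu_e(p)$ and $\nu_\sigma(p)\ge\frac14|p||\sigma-e|^2-\nu_e(p)$.

\subsection{The cost of changing direction}
Let $\pi_j(z)$ be the probability that $z$ restarts at level $j$. The dependence of the state on the point is measured by the lower semicontinuous function
\[
G_j(z):=\sup\Big\{\frac{\PP(X_j(x)\ne X_j(x'))}{|x-x'|}:\ x,x'\in B(z,10\cdot2^j),\ x\ne x'\Big\}.
\]
Note that $G_{J+1}=0$. For $n\ge0$ define
\[
K_n:=\sum_j\int\pi_j\,|\nabla f_{j-n}|,\qquad Z_n:=\sum_j2^j\int G_j\,|\nabla f_{j-n}| .
\]

\begin{proposition}\label{prop:cost}
For all $n\ge0$ we have $K_n\le C(n+N)$ and $Z_n\le C\sqrt d\,\Lambda^{-1}(n+N)$.
\end{proposition}

\begin{proof}
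We first bound $Z_n$ in terms of $K_n$ and $Z_{n+1}$. Let $x,x'\in B(z,10\cdot2^j)$. If the states of these points agree at level $j+1$ but not at level $j$, then the points lie in different cubes of $\CQ_j$ and one of them restarts. The grid separates them with probability at most $\sqrt d\,|x-x'|/\ell_j$. In particular $G_j\le G_{j+1}+\sqrt d/\ell_j$, so that
\begin{equation}\label{apriori}
G_j\le2\sqrt d/\ell_j\qquad\text{and}\qquad\sup_nZ_n<\infty .
\end{equation}
To improve on this, suppose that $p:=\nabla f_{j-n}(z)\ne0$. Recall that $\sigma_{j+1}$ is independent of the choices made at level $j$. Using \eqref{gamma1} and Lemma \ref{lem:sample} in the first and third lines, we find
\begin{align*}
|p|\,\PP(x\text{ restarts at level }j\mid\CQ_j)
&\le2|p|\,\E\gamma(\sigma_{j+1}(x),\hat p)+C\nu_{j,n}(z)\\
&\le2|p|\,\E\gamma(\sigma_{j+1}(z),\hat p)+C2^jG_{j+1}(z)|p|+C\nu_{j,n}(z)\\
&\le4|p|\,\pi_j(z)+C2^jG_{j+1}(z)|p|+C\nu_{j,n}(z).
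\end{align*}
The same holds for $x'$. Hence
\[
2^jG_j|\nabla f_{j-n}|\le\Big(\frac12+\frac{C\sqrt d}\Lambda\Big)2^{j+1}G_{j+1}|\nabla f_{j-n}|+\frac{C\sqrt d}\Lambda\big(\pi_j|\nabla f_{j-n}|+\nu_{j,n}\big).
\]
Integrating, summing over $j$ and using \eqref{telescope}, we obtain
\begin{equation}\label{Z}
Z_n\le\Big(\frac12+\frac{C\sqrt d}\Lambda\Big)Z_{n+1}+\frac{C\sqrt d}\Lambda(K_n+n+N).
\end{equation}

Next we bound $K_n$. Let $\bar\sigma_j:=\E\sigma_j$. By construction,
\[
\bar\sigma_j(z)-\bar\sigma_{j+1}(z)=\E\big[\gamma(\sigma_{j+1}(z),e_{Q_j(z)})\,(e_{Q_j(z)}-\sigma_{j+1}(z))\big].
\]
So \eqref{gamma2}, Lemma \ref{lem:sample} and \eqref{telescope} give
\[
\tfrac1{400}K_n\le\sum_j\int(\bar\sigma_j-\bar\sigma_{j+1})\cdot\nabla f_{j-n}+4(n+2N).
\]
Since $\bar\sigma_{J+1}=0$ and $f_{j-n}=A_{2^{j-n}}f_{j-n-1}$, summation by parts turns the sum into
\[
\int\bar\sigma_{-J}\cdot\nabla f_{-J-n}+\sum_{j>-J}\int\big(A_{2^{j-n}}\bar\sigma_j-\bar\sigma_j\big)\cdot\nabla f_{j-n-1}.
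\]
As $|A_{2^{j-n}}\bar\sigma_j-\bar\sigma_j|\le2^{j+1}G_j$, this is at most $1+2Z_{n+1}$. Thus
\begin{equation}\label{K}
K_n\le C(n+N)+CZ_{n+1}.
\end{equation}
Insert \eqref{K} in \eqref{Z}. If $N_0$ is large, we get $Z_n\le\frac34Z_{n+1}+C\sqrt d\,\Lambda^{-1}(n+N)$. In view of \eqref{apriori}, iterating this gives the bound for $Z_n$. The bound for $K_n$ then follows from \eqref{K}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Smooth functions}
Let $f\in C_c^\infty(\R^d)$ be non-negative with $\|\nabla f\|_1=1$, and let $\theta$ be a unit vector. For $t\in[1,2]$, put $u_j:=S_{2^jt}f$ and $u:=\max_{|j|\le J}u_j$. As $J\to\infty$, $u$ converges uniformly to $Mf$, which is Lipschitz. By lower semicontinuity and Fatou's lemma, \eqref{directional} for $f$ will follow once we show that
\begin{equation}\label{goal}
\int_1^2\|\partial_\theta u\|_1\dd t\le CN,
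\end{equation}
with $C$ independent of $J$.

For levels $j\le a$, define
\[
u_{a,j}:=\max_{j\le i\le a}u_i,\qquad u_{a,a+1}:=f_a,\qquad w_{a,j}:=u_{a,j}-u_{a,j+1}.
\]
These are deterministic, compactly supported Lipschitz functions. For each $x$ and each outcome of the construction in Section \ref{sec:directions}, the levels split into \emph{runs}, that is, maximal intervals $b\le j\le a$ on which the state $X_j(x)=(a,\sigma)$ is constant. For a.e.\ $x$, the gradient $\nabla u(x)$ equals $\nabla u_{a,b}(x)$ for one of the runs. Likewise, for every run, $\nabla u_{a,b}(x)=\nabla u_j(x)$ for some $j$ in that run.

For any $p\in\R^d$ we have
\[
\tfrac1{10}|\theta\cdot p|\le\sigma\cdot p+\sum_\pm\big((\sigma\pm\tfrac1{10}\theta)\cdot p\big)_- .
\]
Apply this to $p=\nabla u_{a,b}(x)$, write $u_{a,b}=f_a+\sum_{j=b}^aw_{a,j}$ in the first term on the right, and sum over all runs. We obtain, a.e.\ in $\R^d$,
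\begin{equation}\label{three}
\tfrac1{10}|\partial_\theta u|\le\sum_j\one_{\{a_j=j\}}\,\sigma_j\cdot\nabla f_j+\sum_j\sum_{a\ge j}\one_{\{a_j=a\}}\,\sigma_j\cdot\nabla w_{a,j}+\sum_j\sum_\pm\big((\sigma_j\pm\tfrac1{10}\theta)\cdot\nabla u_j\big)_- .
\end{equation}
We integrate in $x$ and $t$, take expectations, and treat the three terms in turn.

The first term contributes at most $K_0\le CN$, by Proposition \ref{prop:cost}.

For the second term, let $F_{a,j}:=\E[\one_{\{a_j=a\}}\sigma_j]$. We have
\[
\sum_a|F_{a,j}(x)-F_{a,j}(x')|\le2\,\PP(X_j(x)\ne X_j(x')).
\]
So these vector fields are Lipschitz by \eqref{apriori}, and
\begin{equation}\label{div}
\sum_a|\Div F_{a,j}(x)|\le2d\,G_j(z)\qquad\text{for a.e.\ }x\in B(z,10\cdot2^j).
\end{equation}
Next, $w_{j,j}=u_j-f_j$, while $0\le w_{a,j}\le(u_j-u_{j+1})_+$ for $a>j$. Thus
\[
|w_{a,j}|\le2O_j,\qquad\text{where}\quad O_j:=\sup_{2^j\le r\le2^{j+3}}|A_rf-f_j| .
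\]
From the inequality $|A_rg-g|\le\int_0^rA_\rho|\nabla g|\dd\rho$ and the expansion $f_j-f=\sum_{n\ge1}(f_{j-n+1}-f_{j-n})$ we get
\[
|A_rf-f_j|\le\int_0^rA_\rho|\nabla f_j|\dd\rho+\sum_{n\ge1}A_r\int_0^{2^{j-n+1}}A_\rho|\nabla f_{j-n}|\dd\rho .
\]
The supremum of $\phi_r$ over $2^j\le r\le2^{j+3}$ has integral $1+d\log8$. Hence $O_j\le\sum_{n\ge0}\psi_{j,n}*|\nabla f_{j-n}|$, where the functions $\psi_{j,n}\ge0$ are supported in $\overline B(0,9\cdot2^j)$ and satisfy $\int\psi_{j,n}\le Cd\,2^{j-n}$. By integration by parts, \eqref{div} and Proposition \ref{prop:cost}, the second term contributes at most
\[
\sup_t\Big|\sum_j\sum_{a\ge j}\int w_{a,j}\Div F_{a,j}\Big|\le Cd^2\sum_{n\ge0}2^{-n}Z_n\le Cd^{5/2}\Lambda^{-1}N\le CN .
\]

For the third term, fix $j$. Call \emph{cells} the interiors of the intersections $Q\cap Q'_{j+1}\cap\dots\cap Q'_J$ with $Q\in\CQ_j$ and $Q'_i\in\CQ_i$. They depend only on the grids, and they cover $\R^d$ up to a null set. On each cell $v=\sigma_j\pm\theta/10$ is constant and independent of $t$, and $|v-e_Q|\le1/3$ by \eqref{close}. Apply Proposition \ref{prop:band} on each cell with $e=e_Q$, and then take the expectation in $\xi_j$ using Lemma \ref{lem:sample}. This shows that level $j$ contributes at most
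\[
C\sum_{n\ge N}2^{-(n-N)/8}\int\nu_{j,n}(z)\;\E\,\#\{\text{cells meeting }B(z,6\cdot2^j)\}\dd z .
\]
A fixed axis-parallel cube of side $12\cdot2^j$ meets on average $(1+12\cdot2^j/\ell_i)^d$ cubes of $\CQ_i$. Since the grids are independent, the expected number of cells is at most
\[
\prod_{i\ge j}\big(1+12\cdot2^j/\ell_i\big)^d\le\exp(24d/\Lambda)\le2 .
\]
Summing over $j$ with \eqref{telescope}, the third term contributes at most $C\sum_{n\ge N}2^{-(n-N)/8}(n+2N)\le CN$.

This proves \eqref{goal}. As $N\le C\log(2d)$, it gives \eqref{directional} for non-negative $f\in C_c^\infty(\R^d)$. Since
\begin{equation}\label{average}
|p|\le C\sqrt d\fint_{\mathbb S^{d-1}}|\theta\cdot p|\dd\theta\qquad\text{for all }p\in\R^d,
\end{equation}
we also obtain \eqref{HO} for these functions, with constant $C\sqrt d\log(2d)$.

\subsection{General functions}\label{sub:general}
Passing to $|f|$ does not increase the variation, so we may assume that $f\ge0$. If $f\in BV(\R^d)$, choose non-negative $g_k\in C_c^\infty(\R^d)$ with $g_k\to f$ in $L^1$ and $\|\nabla g_k\|_1\to|Df|(\R^d)$. By the Sobolev inequality and interpolation, $g_k\to f$ in $L^p$ for some $p>1$, and hence $Mg_k\to Mf$ in $L^p$. By lower semicontinuity, both inequalities pass to $f$ with the same constants.

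It remains to check that $Mf$ is weakly differentiable if $f\in W^{1,1}(\R^d)$. This is known \cite{LW,Lo}, but we include a short argument. Choose $g_k\to f$ in $W^{1,1}$ as above, in such a way that $h_k:=g_{k+1}-g_k$ satisfies $\sum_k\|h_k\|_{W^{1,1}}<\infty$. Each $Mh_k$ is Lipschitz and vanishes at infinity, so its supremum on a line is at most its variation there. By the $BV$ estimate, Fubini's theorem and Fatou's lemma, almost every line $L$ parallel to a coordinate axis satisfies
\[
\sum_k\big(\sup_LMh_k+\operatorname{Var}_Lh_k\big)<\infty\qquad\text{and}\qquad\liminf_{k\to\infty}\operatorname{Var}_LMg_k<\infty .
\]
On such a line, $g_k$ converges uniformly to an absolutely continuous function $\tilde f$. Moreover, $|A_rf-A_rg_k|\le\sum_{l\ge k}Mh_l\to0$, uniformly on $L$ and in $r$. Hence $Mf$ is continuous and of bounded variation on $L$, and $A_rf\to\tilde f$ on $L$ as $r\to0$. At each point of $L$, therefore, $Mf$ equals either $\tilde f$ or one of the Lipschitz functions $\sup_{r\ge1/n}A_rf$, $n\ge1$. So $Mf|_L$ maps null sets to null sets, and it is absolutely continuous by the Banach--Zarecki theorem. Its derivatives along the axes are integrable on $\R^d$, again by Fatou's lemma, and thus $Mf\in W^{1,1}_{\rm loc}(\R^d)$.

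\subsection{The lower bound}
This is contained in \cite[Corollary 1.5]{CW}; we give a direct proof for completeness. Let $B:=B(0,1)$ and $u:=M\one_B$. By \S\ref{sub:general}, $|Du|(\R^d)\le\mathbf C_d\,d\omega_d$. The coarea formula and the isoperimetric inequality give $|Du|(\R^d)\ge d\omega_d$. Thus $\mathbf C_d\ge1$, and we may assume that $d\ge16$.

Let $2\le R:=|x|\le\sqrt d$ and $r:=(R^2-1)^{1/2}$. The ball $B(x,r)$ contains the cap $\{y\in B:y\cdot x\ge1\}$, whose volume is at least
\begin{align*}
\frac{\omega_{d-1}R}2\int_{1/R}^{2/R}s(1-s^2)^{\frac{d-1}2}\dd s
&=\frac{\omega_{d-1}R}{2(d+1)}\Big((1-R^{-2})^{\frac{d+1}2}-(1-4R^{-2})^{\frac{d+1}2}\Big)\\
&\ge c\,\frac{\omega_{d-1}R}d\Big(\frac rR\Big)^{d+1}.
\end{align*}
Here we used that $(1-4R^{-2})/(1-R^{-2})\le1-3/d$. As $\omega_{d-1}\ge c\sqrt d\,\omega_d$, it follows that $u(x)\ge c\,d^{-1/2}R^{1-d}$. Now test $Du$ against the field $x/|x|$, which is legitimate because $u$ is bounded and decays like $|x|^{-d}$. This gives
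\[
|Du|(\R^d)\ge(d-1)\int\frac{u(x)}{|x|}\dd x\ge c\sqrt d\;d\omega_d\int_2^{\sqrt d}\frac{\mathrm dR}R\ge c\sqrt d\,\log(2d)\;d\omega_d ,
\]
which is the lower bound in \eqref{main}. By \eqref{average} and rotation invariance, it also shows that the order $\log(2d)$ in \eqref{directional} is optimal. The proof of Theorem \ref{thm:main} is complete. \qed

\begin{remark*}
Theorem \ref{thm:main} determines $\mathbf C_d$ only up to an absolute factor, and so it does not decide the conjecture that $\mathbf C_1=1$. We also make no claim about the general radially decreasing kernels considered in \cite{CW}.
\end{remark*}

\end{document}
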